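\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\title{Graph closures and derived categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\step}[1]{\paragraph{(4.#1)}}
\newcommand{\OO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cK}{\mathcal K}
\newcommand{\cI}{\mathcal I}
\newcommand{\R}{\mathbf R}
\newcommand{\D}{\operatorname{D}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\dep}{\operatorname{depth}}
\newcommand{\Ltensor}{\stackrel{\mathbf L}{\otimes}}
\newcommand{\lra}{\longrightarrow}

\begin{document}
\maketitle

\section{Introduction}

This paper gives a short proof of T. Bridgeland's theorem
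\cite[Theorem 1.1]{Br} that crepant resolutions of a terminal threefold
are derived equivalent. The idea is to use the graph of the birational
map as a kernel, and to check directly that its dual is an inverse.
We prove

\begin{thm}
\label{main}
Let $f_1\colon Y_1\to X$ and $f_2\colon Y_2\to X$ be any two crepant
resolutions of a projective threefold with terminal singularities. Let
$\Gamma\subset Y_1\times Y_2$ be the closure of the graph of
$f_2^{-1}\circ f_1$, with its reduced scheme structure. Then the
Fourier-Mukai functor with kernel $\OO_\Gamma$ is an equivalence
$\D(Y_1)\lra\D(Y_2)$, and it restricts to an equivalence
$\D^b(Y_1)\lra\D^b(Y_2)$.
\end{thm}

The existence of an equivalence was conjectured by A.I. Bondal and
D.O. Orlov, who treated the first examples \cite{BO}. Bridgeland's proof
factors the birational map into flops, constructs each flop as a moduli
space, and appeals to the intersection theorem. J.-C. Chen \cite{Ch}
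identified the kernel for a single flop as the structure sheaf of the
fibre product; see also A. Bodzenta and Bondal \cite{BB}.
M. Van den Bergh \cite{VdB} found a second proof, which constructs
tilting bundles on both sides of a flop and compares their endomorphism
algebras, using the fact that the singularities are hypersurface double
points. Over an affine base this comparison can be replaced by the
theorem of O. Iyama and I. Reiten \cite{IR} on non-commutative crepant
resolutions, which has a short proof due to Iyama and M. Wemyss
\cite{IW}.

The argument below needs no moduli spaces, perverse sheaves or tilting
theory. Nor does it use a factorisation into flops, the classification
of terminal singularities, the intersection theorem, or a criterion for
a functor to be an equivalence. Its tools are Grothendieck duality,
Grauert-Riemenschneider vanishing and the basic properties of depth.
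Both resolutions are taken as given, so we do not recover Bridgeland's
description of a flop as a moduli space.

\medskip

The example to keep in mind is the flop of a rational curve with normal
bundle $\OO(-1)\oplus\OO(-1)$. There $\Gamma$ is the blow-up of the
curve, and the inverse of the kernel $\OO_\Gamma$ is $\OO_\Gamma(E)$,
where $E$ is the exceptional divisor. In general $\Gamma$ may be
singular, and the part of $\OO_\Gamma(E)$ is played by a shifted and
twisted derived dual $\cQ$ of $\OO_\Gamma$.

The first point is that $\cQ$ is still a sheaf. Any higher cohomology
sheaf would be supported in dimension at most one and would have zero
direct image on both $Y_1$ and $Y_2$. This is impossible, because no
curve is contracted by both projections.

Now let $\cK$ be the convolution of $\OO_\Gamma$ with $\cQ$. Since
$\OO_\Gamma$ is a quotient of the trivial bundle, and all the fibres
involved have dimension at most one, $\cK$ lies in degrees $\leq 0$.
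Crepancy makes $\cK$ self-dual, and this forces it to be a
Cohen-Macaulay sheaf. Such a sheaf is determined by its restriction away
from the exceptional curves, where it is the structure sheaf of the
diagonal.

Two of these ideas come from other settings. R. Bezrukavnikov and
S. Riche \cite{BR} showed that closures of graphs give the braid group
action on the derived category of the Grothendieck-Springer resolution,
and that these closures are Cohen-Macaulay; their proof uses
representation theory in positive characteristic. The method of showing
that a convolution is a Cohen-Macaulay sheaf by bounding its support,
its degrees and the degrees of its dual is taken from D. Arinkin's work
on compactified Jacobians \cite[Section 7]{Ar}. What is added here is
that, for threefolds, everything this method requires follows from the
dimension of the fibres.

\medskip

Section 2 recalls some standard facts about duals and direct images.
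In Section 3 we introduce the two kernels and state
Proposition \ref{cm}, which says that $\cQ$ is a sheaf.
Theorem \ref{main} is deduced in Section 4, and Proposition \ref{cm}
is proved in Section 5.

\medskip

\noindent{\bf Notation.} We work over $\mathbb C$, and a sheaf means a
coherent sheaf. As in \cite{Br}, $\D(Y)$ is the derived category of
unbounded complexes of quasi-coherent $\OO_Y$-modules with coherent
cohomology, and $\D^b(Y)$ is its bounded part. An object $E$ lies in
degrees $\leq n$ if its cohomology sheaves $H^j(E)$ vanish for $j>n$,
and similarly for $\geq n$. Supports are taken set-theoretically. The
letter $\xi$ denotes a point which need not be closed, and $\codim\xi$
is the codimension of its closure in the ambient non-singular variety.


\section{Duals and direct images}

This section collects the general results we shall use. Throughout, $M$
is a non-singular projective variety, and
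$E^\vee=\R\mathcal Hom(E,\OO_M)$ is the derived dual of an object $E$ of
$\D^b(M)$. Since $E$ is perfect one has $E^{\vee\vee}\cong E$, and
dualising commutes with derived pullbacks and tensor products.

\begin{prop}
\label{std}
Let $F$ be a sheaf on $M$.
\begin{description}
\item[(a)] $F^\vee$ lies in degrees $\geq\codim\Supp F$.

\item[(b)] For each $\xi\in\Supp F$,
\[\max\{j: H^j(F^\vee)_\xi\neq 0\}=\codim\xi-\dep F_\xi.\]

\item[(c)] If $\iota\colon M^\circ\hookrightarrow M$ is an open subset,
and $\dep F_\xi\geq 2$ for all $\xi\in\Supp F\setminus M^\circ$, then
$F\cong\iota_*\iota^*F$.

\item[(d)] Suppose that $M=B\times Y$, with $B$ and $Y$ non-singular and
$\dim Y=3$. Let $\pi\colon M\to B$ be the projection and $\omega_\pi$
the pullback of $\omega_Y$. Then for all $E\in\D^b(M)$,
\[(\R\pi_*E)^\vee\cong\R\pi_*(E^\vee\otimes\omega_\pi[3]).\]
\end{description}
\end{prop}

\noindent These are textbook results. Part (a) is the description of
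grade by Ext groups \cite[Section 1.2]{BH}, part (b) is the
Auslander-Buchsbaum formula \cite[Theorem 1.3.3]{BH}, part (c) is
\cite[Th\'eor\`eme 5.10.5]{EGA}, and part (d) is Grothendieck duality
for a projection \cite[Theorem 3.34]{Hu}.

\medskip

For the next two lemmas, let $\pi\colon M\to B$ be a morphism to a
projective variety, and $Z\subset M$ a closed subset which meets each
fibre of $\pi$ in dimension at most one. Arguments of this type are
familiar from \cite[Section 3]{Br} and \cite[Section 3]{VdB}.

\begin{lemma}
\label{two}
If $E\in\D^b(M)$ is supported on $Z$, there are exact sequences
\[0\lra\R^1\pi_*H^{j-1}(E)\lra H^j(\R\pi_*E)\lra\pi_*H^j(E)\lra 0.\]
\end{lemma}

\begin{proof}
A sheaf $F$ supported on $Z$ is a sheaf on some thickening of $Z$, so
$\R^p\pi_*F=0$ for $p\geq 2$ by \cite[Corollary III.11.2]{Ha}. Hence the
spectral sequence $\R^p\pi_*H^q(E)\Rightarrow H^{p+q}(\R\pi_*E)$ is
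concentrated in the columns $p=0,1$.
\end{proof}

\begin{lemma}
\label{quot}
Let $F$ be a sheaf supported on $Z$ with $\R^1\pi_*F=0$. Then for any
closed subscheme $S\subset M$ the object $\R\pi_*(\OO_S\Ltensor F)$ lies
in degrees $\leq 0$.
\end{lemma}

\begin{proof}
The ideal sheaf $\cI_S$ gives a triangle
\[\R\pi_*F\lra\R\pi_*(\OO_S\Ltensor F)\lra\R\pi_*(\cI_S\Ltensor F[1]).\]
The object $\cI_S\Ltensor F[1]$ is supported on $Z$ and lies in degrees
$\leq -1$. By Lemma \ref{two} and the hypothesis on $F$, both outer
terms of the triangle lie in degrees $\leq 0$. So the middle term does
too.
\end{proof}


\section{The graph and its dual}

In this section we define the two kernels and compute their direct
images. Let $X$ be a projective threefold with terminal singularities.
A \emph{crepant resolution} of $X$ is a birational morphism
$f\colon Y\to X$, with $Y$ non-singular and projective, such that
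$\omega_X$ is invertible and $f^*\omega_X=\omega_Y$.\footnote{This is
the convention of \cite[(4.1)]{Br}. It is no more general to ask only
that $K_Y=f^*K_X$ as $\mathbb Q$-divisors. In that case the relative
basepoint-free theorem \cite[Theorem 3.24]{KM} shows that
$\omega_Y^{\otimes m}$ is $f$-generated for all large $m$. Having degree
zero on contracted curves, it is the pullback of a line bundle on $X$.
Taking two consecutive values of $m$ gives $\omega_Y=f^*L$, and
$L\cong\omega_X$ because these reflexive sheaves agree in codimension
one.}

Since $X$ is terminal, $f$ contracts no divisor. By Zariski's main
theorem it is therefore an isomorphism over the complement of a finite
set, and its fibres have dimension at most one. The
Grauert-Riemenschneider theorem \cite[Corollary 2.68]{KM} states that
$\R^jf_*\omega_Y=0$ for $j>0$, so the projection formula gives
\begin{equation}
\label{gr}
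\R^1f_*\OO_Y=0.
\end{equation}
We need nothing further about the geometry of $f$.

\medskip

Now take $f_1$, $f_2$ and $\Gamma$ as in Theorem \ref{main}. Write
$\pi_i\colon Y_1\times Y_2\to Y_i$ for the projections, $p_i$ for their
restrictions to $\Gamma$, and put $\omega_i=\pi_i^*\omega_{Y_i}$. The
scheme $\Gamma$ is an integral threefold, the morphisms $p_i$ are
birational, and $f_1\circ p_1=f_2\circ p_2$. Each fibre of $p_1$ embeds
in a fibre of $f_2$, and so has dimension at most one. The same bound
holds for $p_2$.

The restrictions of $\omega_1$ and $\omega_2$ to $\Gamma$ are both the
pullback of $\omega_X$. Thus
$\OO_\Gamma\otimes\omega_1^{-1}\cong\OO_\Gamma\otimes\omega_2^{-1}$, and
dualising gives the isomorphism in the following definition.

\begin{defn}
The objects $\cP$ and $\cQ$ of $\D^b(Y_1\times Y_2)$ are
\begin{equation}
\label{def}
\cP=\OO_\Gamma,\qquad
\cQ=\cP^\vee\otimes\omega_1[3]\cong\cP^\vee\otimes\omega_2[3].
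\end{equation}
\end{defn}

\noindent Both objects are supported on $\Gamma$, and both are unchanged
when the roles of $Y_1$ and $Y_2$ are exchanged.

\begin{lemma}
\label{push}
For $i=1,2$ one has $\R\pi_{i*}\cP\cong\OO_{Y_i}$ and
$\R\pi_{i*}\cQ\cong\OO_{Y_i}$.
\end{lemma}

\begin{proof}
By symmetry we may take $i=1$. The morphism
\[g=\id\times f_2\colon Y_1\times Y_2\lra Y_1\times X\]
has fibres of dimension at most one, and $\R^1g_*\OO_{Y_1\times Y_2}=0$
by (\ref{gr}) and flat base-change. Lemma \ref{quot}, with
$F=\OO_{Y_1\times Y_2}$ and $S=\Gamma$, gives $\R^jg_*\OO_\Gamma=0$ for
$j>0$. The restriction of $g$ to $\Gamma$ is $p_1$ followed by the
closed embedding $(\id,f_1)\colon Y_1\to Y_1\times X$. Hence
$\R^jp_{1*}\OO_\Gamma=0$ for $j>0$. Also $p_{1*}\OO_\Gamma=\OO_{Y_1}$,
because $p_1$ is a proper birational morphism from an integral scheme to
a normal one. This proves the first statement. The second follows from
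it, since Proposition \ref{std}(d) and (\ref{def}) give
$\R\pi_{1*}\cQ\cong(\R\pi_{1*}\cP)^\vee$.
\end{proof}

The only other property of the kernels that we need is proved in
Section~5.

\begin{prop}
\label{cm}
The object $\cQ$ is a sheaf. Equivalently, $\Gamma$ is Cohen-Macaulay.
\end{prop}


\section{Convolution and the derived equivalence}

In this section we prove Theorem \ref{main}, granting
Proposition \ref{cm}, by showing that the kernels $\cP$ and $\cQ$ are
mutually inverse.

\step{1} Consider the functors
\begin{align*}
\Phi(-)&=\R\pi_{2*}(\cP\Ltensor\pi_1^*(-))\colon\D(Y_1)\lra\D(Y_2),\\
\Psi(-)&=\R\pi_{1*}(\cQ\Ltensor\pi_2^*(-))\colon\D(Y_2)\lra\D(Y_1).
\end{align*}
The kernels are perfect, and the projections are flat and proper. So
these functors have finite cohomological amplitude, and they preserve
both coherence and boundedness of cohomology.

Define three projections from $Y_1\times Y_2\times Y_1$ by
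\[a(y,w,y')=(y,w),\qquad b(y,w,y')=(y',w),\qquad c(y,w,y')=(y,y').\]
The composite $\Psi\circ\Phi$ is the Fourier-Mukai functor with kernel
\[\cK=\R c_*(a^*\cP\Ltensor b^*\cQ)\in\D^b(Y_1\times Y_1).\]
This is the usual composition formula \cite[Proposition 5.10]{Hu}. Its
proof uses only the projection formula and flat base-change, which hold
for unbounded complexes \cite[Propositions 3.9.4 and 3.9.5]{Li}.

On $Y_1\times Y_1$, write $\Delta$ for the diagonal, $q$ for the second
projection, and $\sigma$ for the involution exchanging the factors. Let
$U\subset X$ be the largest open subset over which both $f_1$ and $f_2$
are isomorphisms. Put $V=f_1^{-1}(U)$ and $C=Y_1\setminus V$, so that
$\dim C\leq 1$.

\step{2} The object $\cK$ is supported on $\Delta\cup(C\times C)$, and
over $V\times V$ it is isomorphic to $\OO_\Delta$.

\begin{proof}
If $(y,w)$ and $(y',w)$ both lie on $\Gamma$ then $f_1(y)=f_1(y')$, so
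either $y=y'$ or $y,y'\in C$. This gives the first statement.

Inside $V\times Y_2$ the scheme $\Gamma$ is the graph of an open
embedding $h\colon V\to Y_2$. There $\cQ$ is a line bundle on this
graph, and it is trivial by Lemma \ref{push}. Thus on
$V\times Y_2\times V$ the objects $a^*\cP$ and $b^*\cQ$ are the
structure sheaves of the non-singular subvarieties $\{w=h(y)\}$ and
$\{w=h(y')\}$. These meet transversally, and $c$ maps their intersection
isomorphically onto the diagonal of $V\times V$.
\end{proof}

\step{3} The object $\cK$ lies in degrees $\leq 0$.

\begin{proof}
By Proposition \ref{cm}, $F=b^*\cQ$ is a sheaf. It is supported on
$Z=b^{-1}(\Gamma)\cong Y_1\times\Gamma$, and the restriction of $c$ to
$Z$ is $\id\times p_1$, which has fibres of dimension at most one. Flat
base-change and Lemma \ref{push} give
\[\R c_*F\cong q^*\R\pi_{1*}\cQ\cong\OO_{Y_1\times Y_1},\]
so $\R^1c_*F=0$. Finally $a^*\cP=\OO_S$, where $S=a^{-1}(\Gamma)$. Now
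apply Lemma \ref{quot}.
\end{proof}

\step{4} There is an isomorphism
$\cK^\vee[3]\cong\sigma^*\cK\otimes q^*\omega_{Y_1}^{-1}$.

\begin{proof}
The two expressions for $\cQ$ in (\ref{def}) give
\[\cP^\vee\otimes\omega_2[3]\cong\cQ,\qquad
\cQ^\vee[3]\cong\cP\otimes\omega_1^{-1}.\]
We have $\omega_c=a^*\omega_2$ and $b^*\omega_1=c^*q^*\omega_{Y_1}$. So
by Proposition \ref{std}(d) and the projection formula,
\begin{align*}
\cK^\vee[3]
&\cong\R c_*\big(a^*(\cP^\vee\otimes\omega_2[3])\Ltensor
 b^*(\cQ^\vee[3])\big)\\
&\cong\R c_*(a^*\cQ\Ltensor b^*\cP)\otimes q^*\omega_{Y_1}^{-1}.
\end{align*}
Exchanging the outer factors of $Y_1\times Y_2\times Y_1$ swaps $a$ with
$b$ and covers $\sigma$. Hence
$\R c_*(a^*\cQ\Ltensor b^*\cP)\cong\sigma^*\cK$.
\end{proof}

\step{5} There is an isomorphism $\cK\cong\OO_\Delta$.

\begin{proof}
By (4.3), $\cK$ is a finite iterated extension of the objects
$H^{-j}(\cK)[j]$ with $j\geq 0$. By (4.2) each of these is supported in
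codimension at least three, so by Proposition \ref{std}(a) its dual lies
in degrees $\geq 3+j$. Thus $\cK^\vee[3]$ lies in degrees $\geq 0$.
Comparing this with (4.3) and (4.4) shows that $\cK$ and $\cK^\vee[3]$
are both sheaves. Proposition \ref{std}(b) now gives
\[\dep\cK_\xi=\codim\xi-3\qquad\text{for all }\xi\in\Supp\cK.\]

A sheaf has depth zero at the generic point of any irreducible component
of its support. So every component of $\Supp\cK$ has dimension three.
Since $C\times C$ has dimension at most two, (4.2) implies that
$\Supp\cK=\Delta$.

A point $\xi\in\Delta$ outside $V\times V$ lies on the diagonal copy of
$C$, so $\codim\xi\geq 5$. Hence both $\cK$ and $\OO_\Delta$ have depth
at least two at $\xi$. If $\iota$ denotes the inclusion of $V\times V$,
then Proposition \ref{std}(c) and (4.2) give
\[\cK\cong\iota_*\iota^*\cK\cong\iota_*\iota^*\OO_\Delta
\cong\OO_\Delta.\qedhere\]
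\end{proof}

\step{6} The functors $\Phi$ and $\Psi$ are mutually inverse
equivalences.

\begin{proof}
By (4.5) we have $\Psi\circ\Phi\cong\id$. Let
$\cK'\in\D^b(Y_2\times Y_2)$ be the object defined in the same way as
$\cK$, but with the roles of $Y_1$ and $Y_2$ exchanged. This exchange
preserves $\cP$ and $\cQ$, so the kernel of $\Phi\circ\Psi$ is the
pullback of $\cK'$ by the involution which swaps the factors of
$Y_2\times Y_2$. By (4.5), applied to the pair $(Y_2,Y_1)$, this is the
structure sheaf of the diagonal. Hence $\Phi\circ\Psi\cong\id$.
\end{proof}

Both functors preserve boundedness, so Theorem \ref{main} follows.


\section{The Cohen-Macaulay property}

It remains to prove Proposition \ref{cm}. The proof uses nothing from
Section 4.

\begin{lemma}
\label{curve}
Let $F$ be a sheaf on $Y_1\times Y_2$ whose support has dimension at
most one. If $\pi_{1*}F=0$ and $\pi_{2*}F=0$, then $F=0$.
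\end{lemma}

\begin{proof}
Suppose that $F\neq 0$, and let $S$ be the subscheme defined by its
annihilator. We claim that one of the maps $\pi_i\colon S\to Y_i$ has a
non-empty finite fibre. This is clear if $S$ is finite. Otherwise $S$
contains an irreducible curve, which cannot be contracted by both
projections, so some $\pi_i(S)$ is infinite. Since $\dim S=1$, only
finitely many fibres of $\pi_i\colon S\to Y_i$ are infinite, and the
claim follows.

Being proper, the map $\pi_i\colon S\to Y_i$ is then finite over some
open subset which meets its image. The direct image of a non-zero sheaf
under a finite morphism is non-zero, so $\pi_{i*}F\neq 0$, a
contradiction.
\end{proof}

\noindent{\bf Proof of Proposition \ref{cm}.}
Since $\Gamma$ has codimension three, $\cQ$ lies in degrees $\geq 0$ by
Proposition \ref{std}(a). Fix $j>0$ and put
\[F=H^j(\cQ)=H^{3+j}(\OO_\Gamma^\vee)\otimes\omega_1.\]
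By Lemma \ref{two}, with $Z=\Gamma$, the sheaf $\pi_{i*}F$ is a quotient
of $H^j(\R\pi_{i*}\cQ)$. So Lemma \ref{push} shows that $\pi_{i*}F=0$
for $i=1,2$.

If $\xi\in\Supp F$ then Proposition \ref{std}(b) gives
\[\codim\xi\geq 4+\dep\OO_{\Gamma,\xi}.\]
In particular $\xi$ is not the generic point of $\Gamma$. Thus
$\OO_{\Gamma,\xi}$ is a local domain which is not a field, and so has
depth at least one. It follows that $\codim\xi\geq 5$. The support of
$F$ therefore has dimension at most one, and $F=0$ by
Lemma \ref{curve}.
\qed


\end{document}
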